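\documentclass[english]{amsart}

\usepackage{babel}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\PN}{{\mathbb P}}
\newcommand{\KQ}{{\mathbb Q}}
\newcommand{\KC}{{\mathbb C}}
\newcommand{\KZ}{{\mathbb Z}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Bp}{{\mathbf B}_+}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sing}{{\rm Sing}}
\newcommand{\lra}{\longrightarrow}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{Smoothing Fano threefolds with hyperquotient singularities}
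\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A complex projective variety $X$ is {\em smoothable} if it is the central fiber of a flat projective family
\[\X \lra \Delta\]
over a disc whose other fibers $\X_t$ are smooth. Every singular point of $X$ is then smoothable as a germ. We ask for the converse when $X$ is a Fano threefold. Here {\em Fano} means only that $X$ is normal and $-K_X$ is an ample $\KQ$--Cartier divisor, and {\em almost Fano} means that $-K_X$ is big and nef.

For log canonical del Pezzo surfaces the converse holds (\cite{HP}, compare \cite{Ma}). In dimension three the closest results are these:
\begin{enumerate}
\item A terminal Gorenstein threefold is smoothable if it is Fano (\cite{F}, \cite{Nam}), or $\KQ$--factorial and almost Fano (\cite{Mi}). Jahnke and Radloff showed that the Picard group does not change in such a smoothing (\cite{JR}).
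\item A Fano threefold with isolated Du Bois complete intersection singularities is smoothable (\cite{FL}, \cite{T}).
\item A terminal Fano threefold without points of type $cAx/4$ deforms to one with only quotient singularities (\cite{S1}).
\end{enumerate}
None of them smooths a point that is not Gorenstein. Such points do occur on limits of smooth Fano threefolds. They are never terminal and need not be log canonical.

We prove the converse for Fano threefolds whose singularities are isolated quotients of complete intersections, with no condition on the index or the discrepancies (Theorem~\ref{smoothing}). The Picard number is again constant, but the Picard group may grow by a finite index (Theorem~\ref{pic}). Ampleness can also be relaxed: a threefold with isolated complete intersection singularities is smoothable as soon as the augmented base locus of $-K_X$ contains no surface. In particular $-K_X$ need not be nef.

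The plan of comparing $X$ with a log resolution is that of Namikawa--Steenbrink \cite{NS} and Gross \cite{G}, adapted to higher index by Sano \cite{S1}. The main new ingredient is Proposition~\ref{local}. It is elementary and equivariant, and it shows that the constant terms of all invariant local equations can be varied independently.

We fall short of a complete answer to the smoothing problem. We do not treat non--isolated singularities or those that are not quotients of complete intersections, and we do not settle the $cAx/4$ case of the Alt{\i}nok--Brown--Reid conjecture (Example~\ref{terminal}).

\section{Hyperquotient Singularities}

A threefold germ $(X,x)$ is a {\em hyperquotient} if
\[(X,x) = (Y,y)/G,\]
where $Y$ is a complete intersection, smooth outside $y$, and $G = G_x$ is a finite group acting freely outside $y$. We allow $Y$ to be smooth and $G$ to be trivial. The link of $Y$ is simply connected (\cite{Ha}), so $G$ is the local fundamental group of $X$ and the presentation is unique.

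In this section $X$ is a normal projective threefold with only hyperquotient singularities, and $X^\circ$ is its smooth locus. Then $X$ is Cohen--Macaulay and $K_X$ is $\KQ$--Cartier.

Choose a minimal embedding $Y \subset \KC^N$ in which $G$ acts linearly. Let $I$ be the ideal of $Y$, write $\m$ for the maximal ideal of the origin, and put
\[Q_x = (I/\m I)^*.\]
This is a representation of $G$ of dimension $c = N-3$. The germ $Y$ is the zero locus of an equivariant map $f = (f_1, \dots, f_c): (\KC^N,0) \to Q_x$ without constant and linear terms.

Both $X$ and $Y$ have depth three, so their deformations are those of the punctured germs (\cite{Sch}). Hence every deformation of $(X,x)$ has the form
\begin{equation} \label{form}
\{F(z,s) = 0\}/G, \qquad F(z,0) = f(z),
\end{equation}
with $F$ equivariant. In particular the semiuniversal base is smooth, with tangent space $T^1_{X,x} = (T^1_Y)^G$. Since $T^1_Y/\m T^1_Y = Q_x$, we have a surjection
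\[c_x: T^1_{X,x} \lra Q_x^G, \qquad f + \epsilon g \longmapsto g(0),\]
which we call the {\em constant term}.

\begin{lemma} \label{necessary}
Let $x$ be a singular point of $X$.
\begin{enumerate}
\item The singular points of the nearby fibers in a deformation of $(X,x)$ are hyperquotients. They are smoothable if $x$ is.
\item If $x$ is smoothable, then $Q_x^G \not= 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By semicontinuity, a fiber $Y_s = \{F(z,s) = 0\}$ has finitely many singular points and finitely many points with non--trivial stabilizer. So $Y_s/G$ has hyperquotient singularities. If $x$ is smoothable, the smooth fibers are dense in the irreducible semiuniversal base. This gives (1).

For (2), if $G$ is trivial, then $Y$ is singular and $Q_x \not= 0$. Suppose that $G$ is non--trivial and $Q_x^G = 0$. Then $F(0,s) = 0$ for all $s$. The image of the origin in $Y_s/G$ has local fundamental group $G$, so it is singular for every $s$.
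\end{proof}

We next describe the global deformations. They are the deformations of the orbifold $\mathfrak X$ with charts $(Y,G)$, which is a reduced local complete intersection. So their tangent space is $T^1_X = \Ext^1(\Omega^1_{\mathfrak X}, \sO_{\mathfrak X})$, and the obstructions lie in $\Ext^2(\Omega^1_{\mathfrak X}, \sO_{\mathfrak X})$ (compare \cite{H}, \S 3).

Let $\sF$ be the sheaf on $X$ given in each chart by $(\Omega^1_Y \otimes \omega_Y)^G$. The conormal sequence
\begin{equation} \label{conormal}
0 \lra \sO_Y^{c} \lra \sO_Y^N \lra \Omega^1_Y \lra 0
\end{equation}
shows that $\sF$ has depth at least two at each closed point. Equivariant duality for the finite maps $Y \to X$, followed by Serre duality, gives
\begin{equation} \label{dual}
\Ext^i(\Omega^1_{\mathfrak X}, \sO_{\mathfrak X}) \simeq \Ext^i_X(\sF, \omega_X) \simeq H^{3-i}(X,\sF)^*.
\end{equation}
By local duality, $T^1_{X,x}$ is dual to $H^2_x(\sF) = H^2_y(\Omega^1_Y \otimes \omega_Y)^G$, and the restriction $T^1_X \to T^1_{X,x}$ is dual to $H^2_x(\sF) \to H^2(X,\sF)$. The quotient $T^1_Y/\m T^1_Y$ is dual to the {\em socle} of $H^2_y(\Omega^1_Y \otimes \omega_Y)$, that is, to the submodule killed by $\m$. Thus $c_x$ is dual to the inclusion
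\[S_x \subset H^2_x(\sF)\]
of the invariant part of this socle.

Fix a log resolution $\mu: W \to X$ obtained by blowing up centers over $\Sing(X)$, with reduced exceptional divisor $E$. We choose it so that the ideals $(\m^{|G|})^G \subset \sO_{X,x}$ become invertible. Put
\[\sG^p = \Omega^p_W(\log E) \otimes \sO_W(\lfloor \mu^*K_X \rfloor).\]
On $W \backslash E = X^\circ$ the sheaf $\sG^1$ agrees with $\sF$. Restriction to a punctured neighborhood of $x$ therefore defines a map $(R^1\mu_*\sG^1)_x \to H^2_x(\sF)$.

\begin{proposition} \label{local}
We have $\mu_*\sG^1 = \sF$, and the image of $(R^1\mu_*\sG^1)_x \to H^2_x(\sF)$ contains $S_x$.
\end{proposition}

\begin{proof}
We work over a small neighborhood of $x$. Let $Z$ be the normalization of $W$ in the covering $Y \backslash \{y\} \to X^\circ$, with maps $q: Z \to W$ and $\nu: Z \to Y$. As $q$ is branched only along $E$, the space $Z$ has quotient singularities.

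The norms $\prod_{g \in G} g\ell$ of the linear forms $\ell$ have no common zero in $\PN_{N-1}$. So $(\m^{|G|})^G$ generates a reduction of $\m^{|G|}$, and $Z$ dominates the normalized blowup of $\m$. Hence
\[\m \sO_Z = \sO_Z(-\Theta)\]
for a Cartier divisor $\Theta$ with support $\nu^{-1}(y) = q^{-1}(E)$.

Let $\Omega = q^*\Omega^1_W(\log E)$ be the bundle of logarithmic forms on $Z$. Since $\nu^*K_Y = q^*\mu^*K_X$, we have
\[\big(q_*(\Omega \otimes \nu^*\omega_Y)\big)^G = \sG^1.\]
K\"ahler differentials on $Y$ pull back to sections of $\Omega$, so $\sF \subset \mu_*\sG^1$. Equality holds because $\sF$ is reflexive.

The sheaf $\omega_Y$ is free and taking invariants is exact. For the second claim it therefore suffices to show that the image of
\[(R^1\nu_*\Omega)_y \lra H^2_y(\Omega^1_Y)\]
contains the socle. We may assume that $Y$ is singular, since otherwise the target is zero.

\vspace{0.2cm}

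Consider the restriction maps
\[\alpha_k: \big(R^2\nu_*\sO_Z(k\Theta)\big)_y \lra H^3_y(\sO_Y).\]
The kernel of $\alpha_1$ is a quotient of $H^2_\Theta(Z, \sO_Z(\Theta))$. This group is dual to $R^1\nu_*\omega_Z(-\Theta)$, which is zero by relative Kawamata--Viehweg vanishing. Hence $\alpha_1$ is injective.

The image of $\alpha_2$ is the kernel of $H^3_y(\sO_Y) \to H^3_\Theta(Z, \sO_Z(2\Theta))$. This last map is dual to the inclusion
\[\nu_*\omega_Z(-2\Theta) \subset \omega_Y,\]
and we claim that the inclusion is proper. Take general linear forms $h_1, h_2$ and write ${\rm div}(\nu^*h_i) = \Theta + H_i$. The curve $C = Y \cap \{h_1 = h_2 = 0\}$ is reduced. It is singular, since its embedding dimension is $N - 2 \geq 2$. By Bertini, $H_1 \cap H_2$ is a smooth curve in the smooth locus of $Z$ with no component in $\Theta$. It is therefore the normalization of $C$.

Suppose that a generator $\theta$ of $\omega_Y$ is a section of $\omega_Z(-2\Theta)$. Then $\theta/h_1h_2$ has poles only along $H_1 + H_2$, and its residue is holomorphic on $H_1 \cap H_2$. But this residue generates $\omega_C$, and the dualizing sheaf of a singular reduced curve contains forms with poles on the normalization. This proves the claim.

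So the image of $\alpha_2$ is a non--zero submodule of the Artinian module $H^3_y(\sO_Y)$. As $Y$ is Gorenstein, the socle of this module is one--dimensional. Hence the image of $\alpha_2$ contains it.

\vspace{0.2cm}

If $h$ is a local equation of $\Theta$, then $dh/h$ is a section of $\Omega$. The coordinates $z_i$ are multiples of $h$, so each $dz_i$ is a section of $\Omega(-\Theta)$. Moreover $\partial f_j/\partial z_i \in \m$. Therefore (\ref{conormal}) extends from $Y \backslash \{y\}$ to a complex
\[\sO_Z(2\Theta)^c \xrightarrow{\;(\partial f_j/\partial z_i)\;} \sO_Z(\Theta)^N \xrightarrow{\;(dz_i)\;} \Omega\]
on $Z$. Let $K^\bullet$ consist of its first two terms, placed in degrees $-1$ and $0$. We obtain a commutative diagram with exact rows
\[\begin{array}{ccccccc}
& & (R^1\nu_*K^\bullet)_y & \lra & (R^2\nu_*\sO_Z(2\Theta))_y^c & \lra & (R^2\nu_*\sO_Z(\Theta))_y^N \\[3pt]
& & \big\downarrow & & \big\downarrow {\scriptstyle \alpha_2} & & \big\downarrow {\scriptstyle \alpha_1} \\[3pt]
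0 & \lra & H^2_y(\Omega^1_Y) & \lra & H^3_y(\sO_Y)^c & \lra & H^3_y(\sO_Y)^N.
\end{array}\]
The zero on the left is $H^2_y(\sO_Y)^N$, and the left vertical map factors through $(R^1\nu_*\Omega)_y$.

Let $\sigma$ lie in the socle of $H^2_y(\Omega^1_Y)$. Its image in $H^3_y(\sO_Y)^c$ lies in the socle, so it equals $\alpha_2(\tau)$ for some $\tau$. Since $\alpha_1$ is injective, $\tau$ maps to zero in the upper right corner. Thus $\tau$ comes from an element of $(R^1\nu_*K^\bullet)_y$, and this element maps to $\sigma$.
\end{proof}

Positivity enters through the augmented base locus $\Bp(-K_X)$. It is the stable base locus of $-K_X - A$ for a sufficiently small ample $\KQ$--divisor $A$ (\cite{ELMNP}). Our condition is
\begin{equation} \label{P}
\dim \Bp(-K_X) \leq 1.
\end{equation}
It holds for Fano threefolds, where the locus is empty.

We use the following form of Akizuki--Nakano vanishing (\cite{AMPW}). Let $V$ be a projective manifold and $D$ a simple normal crossing divisor. Let $P$ be an ample $\KQ$--divisor whose fractional part is supported on $D$. Then
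\begin{equation} \label{AN}
H^i\big(V, \Omega^p_V(\log D)(-\lceil P \rceil)\big) = 0 \quad \mbox{for } i + p < \dim V.
\end{equation}
For other vanishing theorems in terms of $\Bp$ see \cite{Wu}.

\begin{proposition} \label{vanishing}
Assume (\ref{P}). For $i, p \in \{0,1\}$ the restriction
\[H^i(W, \sG^p) \lra H^i(X^\circ, \Omega^p_{X^\circ} \otimes \omega_{X^\circ})\]
is zero. Consequently $H^0(X,\sF) = H^1(X,\sF) = 0$ and $H^2(X,\sO_X) = 0$.
\end{proposition}

\begin{proof}
Put $U = X^\circ \backslash \Bp(-K_X)$. Take $A$ as above and $m$ large and divisible. Let $\lambda: V \to W$ be a sequence of blowups, with centers outside $U$, that resolves the base ideal of $|m(-K_X - A)|$ and makes $D = V \backslash U$ a simple normal crossing divisor. Write $\varphi = \mu\lambda$.

Then $-\varphi^*K_X$ is the sum of $\varphi^*A$, a semiample $\KQ$--divisor and an effective $\KQ$--divisor supported on $D$. Subtracting a suitable small effective $\KQ$--divisor on $D$ makes $\varphi^*A$ ample. Hence
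\[-\varphi^*K_X = P + R\]
with $P$ ample and $R \geq 0$ supported on $D$. Now
\[-\lceil P \rceil = \lfloor \varphi^*K_X + R \rfloor \geq \lambda^*\lfloor \mu^*K_X \rfloor.\]
This gives a map $\lambda^*\sG^p \to \Omega^p_V(\log D)(-\lceil P \rceil)$, which is an isomorphism over $U$. By (\ref{AN}), every class in $H^i(W,\sG^p)$ vanishes on $U$.

The complement of $U$ in the manifold $X^\circ$ has codimension at least two. So for a vector bundle, restriction from $X^\circ$ to $U$ is injective on $H^0$ and $H^1$. This proves the first claim.

The sheaves $\mu_*\sG^1 = \sF$ and $\mu_*\sG^0 = \omega_X$ have depth at least two at the singular points. For $i \leq 1$ their groups $H^i$ therefore inject into those on $X^\circ$. These injections factor through $H^i(W,\sG^p)$, so the groups vanish. Finally, $H^2(X,\sO_X)$ is dual to $H^1(X,\omega_X)$.
\end{proof}

\begin{theorem} \label{main}
Assume (\ref{P}). Then the Kuranishi space of $X$ is smooth, and the map of constant terms
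\[T^1_X \lra \bigoplus_{x \in \Sing(X)} Q_x^{G_x}\]
is surjective.
\end{theorem}

\begin{proof}
By (\ref{dual}) the obstruction space is dual to $H^1(X,\sF)$, which is zero by Proposition~\ref{vanishing}.

The second claim says, dually, that $\bigoplus S_x$ injects into the last term of the exact sequence
\[H^1(X^\circ, \sF) \lra \bigoplus_x H^2_x(\sF) \lra H^2(X,\sF).\]
Let $\sigma \in \bigoplus S_x$ map to zero, and lift it to $\eta \in H^1(X^\circ,\sF)$. By Proposition~\ref{local}, near each singular point $\eta$ extends across $E$ as a class with values in $\sG^1$. By excision its coboundary in $H^2_E(W,\sG^1)$ vanishes. So $\eta$ is the restriction of a class in $H^1(W,\sG^1)$. Proposition~\ref{vanishing} gives $\eta = 0$, and hence $\sigma = 0$.
\end{proof}

\begin{theorem} \label{smoothing}
Let $X$ be a normal projective threefold with hyperquotient singularities.
\begin{enumerate}
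\item If $X$ is Fano, then $X$ is smoothable if and only if each of its singular points is smoothable.
\item Assume (\ref{P}), and assume that $G_x$ acts trivially on $Q_x$ for all $x$. Then $X$ deforms to a threefold with only quotient singularities, and the equivalence in (1) holds.
\end{enumerate}
In particular, if $X$ satisfies (\ref{P}) and has isolated complete intersection singularities, for instance terminal Gorenstein ones, then $X$ is smoothable.
\end{theorem}

\begin{proof}
Let $\X \to B$ be the Kuranishi family. By Theorem~\ref{main} we may take $B$ to be a small ball, over every point of which the family is versal. The family is projective, because $H^2(X,\sO_X) = 0$. The singular points of the fibers form an analytic set $\Sigma$, which is finite over $B$. If one fiber is smooth, then $\Sigma$ maps to a proper analytic subset of $B$, and a general disc through the origin gives a smoothing.

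\vspace{0.2cm}

(1) By (\ref{form}) the relative canonical divisor is $\KQ$--Cartier. After shrinking $B$, all fibers are therefore Fano threefolds with hyperquotient singularities. If the singular points of $X$ are smoothable, then so are all points of $\Sigma$, by Lemma~\ref{necessary}.

Suppose that no fiber is smooth. Over a dense open set $B' \subset B$, the reduced space $\Sigma$ is a non--empty \'etale covering. Among its points over $B'$ choose $x \in \X_b$ with $|G_x|$ minimal. Near $x$ the set $\Sigma$ is a section of $\X \to B$, and the family has the form $\{F(z,s) = 0\}/G_x$.

The preimage of the section consists of one orbit for each $s$. Its stabilizer is the local fundamental group of the corresponding point of $\Sigma$, so by minimality it is all of $G_x$. The preimage thus maps bijectively to the smooth base, and it is the graph of a holomorphic map $s \mapsto z(s)$ with $z(b) = 0$.

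Differentiate $F(z(s),s) = 0$ at $s = b$. Since $F(z,b)$ has no linear terms, we get
\[\frac{\partial F}{\partial s}(0,b) = 0.\]
By versality, $c_x$ vanishes on all of $T^1_{\X_b}$. Theorem~\ref{main}, applied to $\X_b$, gives $Q_x^{G_x} = 0$. This contradicts Lemma~\ref{necessary}.

\vspace{0.2cm}

(2) Write the family near a singular point $x$ of $X$ as in (\ref{form}). By Theorem~\ref{main}, the derivative $\partial F/\partial s$ at the origin maps onto $Q_x$. So the total space $\{F = 0\} \subset \KC^N \times B$ is smooth near the origin, and by Sard's Theorem its general fiber is smooth. Hence the general $\X_b$ has only quotient singularities.

A singular point $x'$ of this kind has $Q_{x'} = 0$. By Lemma~\ref{necessary} it cannot occur if the singular points of $X$ are smoothable.

For the last assertion, all $G_x$ are trivial and (2) applies.
\end{proof}

We now compare $X$ with its smoothing. When all $G_x$ are trivial, (1) below gives $\Pic(X) \simeq \Pic(\X_t)$, as in \cite{JR}.

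\begin{theorem} \label{pic}
Let $X$ be a Fano threefold whose singular points are smoothable hyperquotients, and let $\X \to \Delta$ be a smoothing. For small $t \not= 0$ the following hold.
\begin{enumerate}
\item There is an exact sequence
\[0 \lra \Pic(X) \lra \Pic(\X_t) \lra \bigoplus_x \Hom(G_x, \KC^*).\]
In particular $\rho(X) = \rho(\X_t)$.
\item The degree $(-K_X)^3$ is an even integer and at most $64$. Moreover $\rho(X) \leq 10$, and $X^\circ$ is simply connected.
\item The number of singular points of $X$ is at most
\[18 - \tfrac{1}{2}(-K_X)^3 - \rho(X) + h^{1,2}(\X_t) + h^0(X,T_X).\]
\end{enumerate}
\end{theorem}

\begin{proof}
The fiber $\X_t$ is a smooth Fano threefold, so $\chi(\sO_X) = 1$. We have $H^3(X,\sO_X) = H^0(X,\omega_X)^* = 0$ and $H^2(X,\sO_X) = 0$. Hence $H^1(X,\sO_X) = 0$, and both Picard groups equal the second integral cohomology.

The Milnor fiber at $x$ is $M_x = \widetilde{M}_x/G_x$, where $\widetilde{M}_x$ is a fiber of $\{F = 0\}$. A point of $\widetilde{M}_x$ with non--trivial stabilizer would map to a singular point of $M_x$. So the action is free, and $\widetilde{M}_x$ is the Milnor fiber of $Y$. It is $2$--connected (\cite{Ha}). Therefore
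\[H^1(M_x,\KZ) = 0 \quad \mbox{and} \quad H^2(M_x,\KZ) = H^2(G_x,\KZ) = \Hom(G_x,\KC^*).\]
Topologically, $X$ arises from $\X_t$ by collapsing each $M_x$ to a point. The cohomology sequence of the pair $(\X_t, \bigcup M_x)$ gives (1).

The numerical claims in (2) hold for $\X_t$ (\cite{IP}), hence for $X$. Each $M_x$ is a Stein threefold, so it is built from its boundary by attaching cells of dimension at least three. Thus $\pi_1(X^\circ) \simeq \pi_1(\X_t)$, which is trivial.

For (3), the relative version of (\ref{conormal}) shows that $\sF$ is a flat limit of $\Omega^1_{\X_t} \otimes \omega_{\X_t}$. By (\ref{dual}), Proposition~\ref{vanishing} and Riemann--Roch,
\[h^0(X,T_X) - \dim T^1_X = \chi(T_{\X_t}) = \tfrac{1}{2}(-K_X)^3 - 18 + \rho(X) - h^{1,2}(\X_t).\]
By Theorem~\ref{main} and Lemma~\ref{necessary}, there are at most $\dim T^1_X$ singular points.
\end{proof}

The bound in (3) is attained by the Segre cubic, with $10$ nodes, and by the Burkhardt quartic, with $45$.

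\section{Quotients of Hypersurface Singularities}

When the covers $Y$ are hypersurfaces, Theorem~\ref{smoothing} becomes a test on the group actions. We give this test and then three examples. They show how large the class of threefolds is (Examples~\ref{cones} and \ref{nonnef}) and where the method stops (Example~\ref{terminal}).

\begin{corollary} \label{test}
Let $X$ be as in Section~1 and assume (\ref{P}). Suppose that each singular point has the form $\{f = 0\}/G$, where $f \in \m^2$ is a function on $\KC^4$. Then $X$ is smoothable if and only if, at each of these points, $f$ is invariant and $G$ acts freely on $\KC^4 \backslash \{0\}$.
\end{corollary}

\begin{proof}
If the conditions hold, then $\{f = t\}/G$ is a local smoothing, and Theorem~\ref{smoothing}~(2) applies.

Conversely, let the point be smoothable. Then $f$ is invariant by Lemma~\ref{necessary}. Suppose that some $g \not= 1$ fixes a line pointwise. The restriction of $f$ to this line has an isolated zero at the origin. So every deformation of $f$ has a zero on the line near the origin. Its image in the quotient is singular, a contradiction.
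\end{proof}

\begin{example} \label{cones}
The following cones underlie a construction of Mori (\cite{Mo}). Let $F_d$ define a smooth surface of degree $d \geq 2$ in $\PN_3$. Consider
\[\X = \{F_d(x_0, \dots, x_3) = tw\} \subset \PN(1,1,1,1,d) \times \Delta.\]
The general fiber is $\PN_3$. The central fiber $X$ is Fano, with $-K_X = \sO_X(4)$. Its only singular point is $\{F_d = 0\}/\mu_d$, where $\mu_d$ acts by scalars. For $d \geq 5$ this point is not log canonical.

The group $\Pic(X)$ is generated by $\sO_X(d)$, so it has index $d$ in $\Pic(\X_t)$. The last term in Theorem~\ref{pic}~(1) is therefore needed. Also, unlike canonical Fano threefolds, those in Theorem~\ref{pic} do not form a bounded family.
\end{example}

\begin{example} \label{terminal}
Let $r \geq 3$. Compare the two log terminal points
\[\{xy = z^r + w^r\}/\tfrac{1}{r}(1,-1,1,1) \quad \mbox{and} \quad \{xy = z^r + w^r\}/\tfrac{1}{r}(1,-1,1,0).\]
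The first passes the test of Corollary~\ref{test}. The second is terminal and fails it, because the $w$--axis is fixed. Its equation is invariant, so Theorem~\ref{smoothing}~(2) still deforms it to quotient singularities.

The equation is invariant for all terminal points except those of type $cAx/4$. We thus recover the theorem of \cite{S1}, with ampleness replaced by (\ref{P}). At a point of type $cAx/4$ we have $Q_x^G = 0$, and Theorem~\ref{main} provides no deformation. Alt{\i}nok, Brown and Reid conjectured that every terminal Fano threefold deforms to one with only quotient singularities (\cite{ABR}). Sano reduced this to the simplest point of type $cAx/4$ (\cite{S2}).
\end{example}

\begin{example} \label{nonnef}
Take the $\PN_3$--bundle over $\PN_1$ with fiber class $L$ and fiber coordinates $x, y, z, w$ in the classes
\[M, \quad M - L, \quad M - 3L, \quad M - 3L.\]
Then $M^4 = 7$ and $M + L$ is ample. Let $X \in |3M - 3L|$ have at most isolated singularities, and assume that $y^3$ occurs in its equation. The general member is of this kind: the base locus is the curve $\Gamma = \{y = z = w = 0\}$, and the term $x^2z$ makes it smooth along $\Gamma$.

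We have $-K_X = M - 2L$. For small $\epsilon > 0$, the class $-K_X - \epsilon(M + L)$ is a positive combination of $M - 3L$ and $L$. Hence
\[\Bp(-K_X) \subset X \cap \{z = w = 0\} = \Gamma,\]
and (\ref{P}) holds. On the other hand $-K_X \cdot \Gamma = -2$ and $(-K_X)^3 = 0$. So no deformation of $X$ is almost Fano.

Condition (\ref{P}) cannot be weakened to bigness of $-K_X$. Minagawa found a terminal Gorenstein almost Fano threefold that is not smoothable (\cite{Mi}). By Theorem~\ref{smoothing}, the anticanonical morphism of any such threefold contracts a surface.
\end{example}

\begin{thebibliography}{ELMNP}

\bibitem[ABR]{ABR} S. Alt{\i}nok, G. Brown, M. Reid: Fano 3-folds, K3 surfaces and graded rings. Contemp. Math. {\bf 314} (2002).

\bibitem[AMPW]{AMPW} D. Arapura, K. Matsuki, D. Patel, J. W{\l}odarczyk: A Kawamata--Viehweg type formulation of the logarithmic Akizuki--Nakano vanishing theorem. arXiv:1806.01137.

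\bibitem[ELMNP]{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, M. Popa: Asymptotic invariants of base loci. Ann. Inst. Fourier {\bf 56} (2006).

\bibitem[F]{F} R. Friedman: Simultaneous resolution of threefold double points. Math. Ann. {\bf 274} (1986).

\bibitem[FL]{FL} R. Friedman, R. Laza: Deformations of singular Fano and Calabi--Yau varieties. arXiv:2203.04823.

\bibitem[G]{G} M. Gross: Deforming Calabi--Yau threefolds. Math. Ann. {\bf 308} (1997).

\bibitem[H]{H} P. Hacking: Compact moduli of plane curves. Duke Math. J. {\bf 124} (2004).

\bibitem[HP]{HP} P. Hacking, Yu. Prokhorov: Smoothable del Pezzo surfaces with quotient singularities. Compos. Math. {\bf 146} (2010).

\bibitem[Ha]{Ha} H. Hamm: Lokale topologische Eigenschaften komplexer R\"aume. Math. Ann. {\bf 191} (1971).

\bibitem[IP]{IP} V. A. Iskovskikh, Yu. G. Prokhorov: Fano varieties. Encyclopaedia Math. Sci. {\bf 47}, Springer 1999.

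\bibitem[JR]{JR} P. Jahnke, I. Radloff: Terminal Fano threefolds and their smoothings. Math. Z. {\bf 269} (2011).

\bibitem[Ma]{Ma} M. Manetti: Normal degenerations of the complex projective plane. J. Reine Angew. Math. {\bf 419} (1991).

\bibitem[Mi]{Mi} T. Minagawa: Deformations of weak Fano 3-folds with only terminal singularities. Osaka J. Math. {\bf 38} (2001).

\bibitem[Mo]{Mo} S. Mori: On a generalization of complete intersections. J. Math. Kyoto Univ. {\bf 15} (1975).

\bibitem[Nam]{Nam} Y. Namikawa: Smoothing Fano 3-folds. J. Algebraic Geom. {\bf 6} (1997).

\bibitem[NS]{NS} Y. Namikawa, J. H. M. Steenbrink: Global smoothing of Calabi--Yau threefolds. Invent. Math. {\bf 122} (1995).

\bibitem[S1]{S1} T. Sano: On deformations of $\KQ$-Fano 3-folds. J. Algebraic Geom. {\bf 25} (2016).

\bibitem[S2]{S2} T. Sano: On deformations of $\KQ$-Fano threefolds II. J. Reine Angew. Math. {\bf 730} (2017).

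\bibitem[Sch]{Sch} M. Schlessinger: Rigidity of quotient singularities. Invent. Math. {\bf 14} (1971).

\bibitem[T]{T} A. Tenie: Global smoothing of singular Fano and Calabi--Yau varieties. arXiv:2602.07615.

\bibitem[Wu]{Wu} X. Wu: On the Nakano vanishing theorem. arXiv:2011.13653.

\end{thebibliography}

\end{document}
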